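\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage[mathscr]{euscript}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cl}{\operatorname{Cl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Fact}[Thm]{Fact}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}

\begin{document}
\title[Scaling limits and definable sets]{Scaling limits and definable sets in expansions of the ordered real additive group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E \subseteq \R$ and suppose that $(\R,<,+,E)$ has a decidable theory.
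Then there is an $m$ such that every translation invariant probability measure on the limits of $E$ along any sequence of scales is an at most $m$-to-one extension of a system with discrete spectrum.
We also show that if the hull of a set $E \subseteq \R$ carries a nontrivial weakly mixing measure then $(\R,<,+,E)$ defines every Borel set.
As applications, Presburger arithmetic becomes undecidable when expanded by the Liouville function or by any set of primes of positive relative upper density, and defines multiplication when expanded by any set of positive entropy.
\end{abstract}

\section{Introduction}
\noindent
Let $\cF$ be the set of closed subsets of $\R$.
For $A \subseteq \R$ put
$$ d_A(s) := \min\{1, \operatorname{dist}(s,A)\}, $$
so that $d_\emptyset = 1$.
Locally uniform convergence of the functions $d_A$ makes $\cF$ a compact metrizable space, on which $\R$ acts continuously by $T^t A := A - t$.
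Given a family $\cE$ of subsets of $\R$ and a sequence $(\lambda_j)$ of positive reals, the \textbf{scaling hull} of $\cE$ along $(\lambda_j)$ is the set of all limits
$$ \lim_{j \to \infty} \lambda_j \cl(E_j - t_j), \qquad E_j \in \cE, \ t_j \in \R. $$
It is closed and translation invariant.
When $\lambda_j \to 0$ it records the coarse geometry of $\cE$.
When $\lambda_j = 1$ and $\cE = \{E\}$ we call it the \textbf{hull} of $E$.

\medskip \noindent
Throughout, $G$ is either $\R$ or $\Z$.
An \textbf{invariant measure} is a Borel probability measure $\mu$ on $\cF$ preserved by $T^t$ for all $t \in G$.
An eigenfunction is a nonzero $f \in L^2(\mu)$ such that, for some $\omega \in \R$, we have $f \circ T^t = e^{i\omega t} f$ for all $t \in G$.
The eigenfunctions generate a $\sigma$-algebra $\cK$, the \textbf{Kronecker factor}.
Let $\mu = \int \mu_x \, d\mu(x)$ be the disintegration of $\mu$ over $\cK$.
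We define the \textbf{degree} of $\mu$ to be
$$ \deg \mu := \operatorname*{ess\,sup}_x |\supp \mu_x| \in \{1,2,\ldots,\infty\}. $$
Degree one means that $\mu$ has discrete spectrum.
An ergodic measure has degree at most $m$ exactly when it is an at most $m$-to-one extension of a rotation on a compact abelian group.
We say that $\mu$ is \textbf{weakly mixing} if $\cK$ is trivial.

\medskip \noindent
``Definable'' means first order definable with parameters.
An expansion $\cR$ of $(\R,<,+)$ \textbf{defines all finite graphs} if there is a definable family of directed graphs, with vertex sets contained in $\R$, which contains a copy of every finite directed graph.
Such an $\cR$ has an undecidable theory.
Indeed, the sentences true in all nonempty members of the family separate the valid sentences from those with a finite counterexample, and by Trakhtenbrot's theorem no recursive set does so \cite{BGG}.
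Our main result is Theorem~\ref{thm:main}.

\begin{Thm}\label{thm:main}
Let $\cR$ be an expansion of $(\R,<,+)$ which does not define all finite graphs, for example one with a decidable theory.
Then for every definable family $\cE$ of subsets of $\R$ there is an $m \in \N$ such that every invariant measure on every scaling hull of $\cE$ has degree at most $m$.
\end{Thm}

\noindent
Both rotations and finite extensions occur in decidable structures.
The set $\{\lfloor n\phi \rfloor : n \in \Z\}$, with $\phi$ the golden ratio, codes an irrational rotation and generates a decidable structure \cite{H-two}.
The set of $n \in \N$ whose base $m$ digit sum is divisible by $m$ gives a measure of degree $m$ \cite{Dekking}, and it too generates a decidable structure \cite{Buchi}.
The converse of Theorem~\ref{thm:main} fails for a single set.
The only invariant measure on a scaling hull of $2^\N \cup 3^\N$ is the point mass at $\emptyset$, yet this set makes Presburger arithmetic undecidable \cite{HS}.

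\medskip \noindent
Our starting point is a theorem of Walsberg \cite{Walsberg}.
It states that a nowhere dense $E \subseteq \R$ of positive coarse Minkowski dimension defines all bounded Borel sets over the ordered real vector space.
This extends the case $E = \Z$, due to Hieronymi and Tychonievich \cite{HT}, and its proof uses a generic linear projection.
The scalars cannot be omitted, since $\Z$ and the two examples above have coarse dimension one.
So over $(\R,<,+)$ size alone cannot force wildness, and one wants to know what the large exceptional sets are.
Theorem~\ref{thm:main} says that, as seen by invariant measures, they are all finite extensions of rotations.
When there is no rotation at all we recover Walsberg's conclusion without any scalars.

\begin{Thm}\label{thm:mult}
\leavevmode
\begin{enumerate}
\item Suppose that the hull of $E \subseteq \R$ carries a weakly mixing $\R$-invariant measure which is not a point mass.
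Then $(\R,<,+,E)$ defines every Borel subset of every $\R^n$.
\item Suppose that the subshift generated by $E \subseteq \Z$ has positive topological entropy, or carries a weakly mixing $\Z$-invariant measure which is not a point mass.
Then $(\Z,<,+,E)$ defines multiplication.
\end{enumerate}
\end{Thm}

\noindent
Here is another way to read (1).
If $(\R,<,+,E)$ omits some Borel set then each ergodic $\R$-invariant measure on the hull of $E$, other than a point mass, admits an equivariant measurable map to the hull of a lattice $s\Z$.
Part (1) applies, for instance, to the endpoints of a primitive self-similar tiling of the line whose expansion constant is not a Pisot number \cite{Solomyak}.

\medskip \noindent
Theorem~\ref{thm:main} assumes neither ergodicity nor a fixed scale.
This lets us apply it to sets whose statistics are not understood.

\begin{Cor}\label{cor:arith}
The theory of $(\Z,<,+,E)$ is undecidable in each of the following cases.
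\begin{enumerate}
\item $E$ is the set of positive integers at which the Liouville function equals $1$.
\item $E$ is a subset of positive relative upper density of the primes, or of the sums of two squares.
\item $E = \{a_1 < a_2 < \cdots\}$, and the gaps $g_n = a_{n+1} - a_n$ satisfy $g_n \to \infty$ and $g_{n+1}/g_n \to 1$.
\end{enumerate}
\end{Cor}

\noindent
Case (1) is immediate from Chowla's conjecture, but we know of no earlier unconditional proof.
For the set of all primes, (2) was proved by Bateman, Jockusch, and Woods \cite{BJW} under Dickson's conjecture, and recently by Nieuwveld \cite{Nieuwveld} unconditionally.
Our proof of (2) needs only an upper bound sieve for pairs.
Case (3) covers the values of a nonlinear polynomial, for which see \cite{Putnam, Buchi}.
Theorem~\ref{thm:mult}(2) covers the squarefree integers, treated by Bhardwaj and Tran \cite{BT}.

\medskip \noindent
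These results belong to the program of deriving geometric regularity from logical tameness, see \cite{FHW, HM, HW-tetra}.
Hieronymi and Walsberg \cite{HW-tetra} point out that decidability is the exceptional tameness notion in this program: unlike the others, it does not exclude dense $\omega$-orderable sets.
Undecidability has been established for many particular expansions, see \cite{HS, Konieczny}, and Karimov, Nieuwveld, and Ouaknine \cite{KNO} give a general method based on realizing arbitrary finite configurations.
We are not aware of an earlier dynamical structure theorem for definable sets which assumes only decidability.

\medskip \noindent
The proof has three steps.
We first show that all sufficiently recurrent finite sequences of times are uniformly definable.
This is a relative of the coding by best approximations in \cite{H-discrete, HW-monadic}.
We then choose the times so that the views of a set from these times are independent over $\cK$.
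This is the computation behind Kushnirenko's theorem on sequence entropy \cite{Kushnirenko}, see also \cite{HMY}.
Finally we compare two views to attach a label to each time.
Large degree gives many labels, and hence large graphs.

\section{Dynamical Notions}
\noindent
Fix an invariant measure $\mu$.
We let $\R$ act diagonally on $\cF^2$ and use the maximum norm on $\R^2$.
Densities are taken in the positive elements of $G$.
Fact~\ref{fact:kvn} is classical, see \cite{Glasner}.

\begin{Fact}\label{fact:kvn}
The closed linear span of the eigenfunctions is $L^2(\cK)$.
If $f \perp L^2(\cK)$, $g \in L^2(\mu)$, and $\kappa > 0$, then the set of $t$ with $|\langle f \circ T^t, g \rangle| \geq \kappa$ has density zero.
For each $t \in G$ we have $\mu_{T^t x} = T^t_* \mu_x$ almost everywhere.
\end{Fact}

\begin{Lem}\label{lem:return}
Almost every $y \in \cF^2$, with respect to $\mu \times \mu$, has the following property.
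Given a neighbourhood $O$ of $y$, a $\kappa > 0$, and finitely many pairs $(C,W)$ of Borel subsets of $\cF$, there are arbitrarily large $t \in G$ such that $T^t y \in O$ and, for each of these pairs,
$$ \left| \mu(C \cap T^{-t}W) - \int_C \mu_x(W) \, d\mu(x) \right| < \kappa. $$
\end{Lem}

\begin{proof}
As $L^2(\mu)$ is separable, the frequencies $\omega$ of the eigenfunctions form a countable set $\Omega$.
Let $\Theta$ be the compact group obtained as the closure of $\{ (e^{i\omega t})_{\omega \in \Omega} : t \in G\}$, and let $G$ act on $\Theta$ by rotation.
Apply the pointwise ergodic theorem to the members of a countable base of $\cF^2 \times \Theta$, with the product of $\mu \times \mu$ and Haar measure.
It shows that almost every point returns to each of its neighbourhoods along a set of times of positive lower density.
So for almost every $y$, all $O$, all finite $\Omega_0 \subseteq \Omega$, and all $\kappa' > 0$, the set
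$$ J = \{ t : T^t y \in O \text{ and } |e^{i\omega t} - 1| < \kappa' \text{ for all } \omega \in \Omega_0 \} $$
has positive lower density.

For each pair write $1_W = \varphi + \psi$ with $\varphi(x) = \mu_x(W)$, so that $\psi \perp L^2(\cK)$.
Since $\varphi$ is a limit of finite sums of eigenfunctions, we can choose $\Omega_0$ and $\kappa'$ so that $\|\varphi \circ T^t - \varphi\|_2 < \kappa/2$ for all $t \in J$ and all our pairs.
Outside a set of density zero we have $|\langle \psi \circ T^t, 1_C \rangle| < \kappa/2$ for all our pairs.
Every remaining $t \in J$ is as required.
\end{proof}

\noindent
We say that $y \in \cF^2$ is \textbf{aperiodic} if $T^t y \neq y$ for all real $t \neq 0$.
We work with pairs because $\mu$ may be a mixture of periodic sets with different periods.

\begin{Lem}\label{lem:aperiodic}
If $\deg \mu > 1$ then the aperiodic points of $\cF^2$ have positive measure.
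\end{Lem}

\begin{proof}
Suppose that almost no pair is aperiodic.
If $\mu$ is concentrated on $\{\emptyset, \R\}$ then it has degree one.
Otherwise Fubini's theorem gives an $A \notin \{\emptyset,\R\}$ which shares a nonzero period with almost every $B$.
The periods of $A$ form a group $s\Z$.
So the increasing sequence of closed invariant sets $X_n = \{ B : T^{n! s} B = B\}$ has a union of full measure.

Let $f$ be continuous on $\cF$.
For $B \in X_n$ the function $t \mapsto f(T^t B)$ has period $n! s$.
Each of its Fourier coefficients, viewed as a function of $B$ and extended by zero off $X_n$, is an eigenfunction or zero.
By Fej\'er's theorem $f 1_{X_n} \in L^2(\cK)$.
Hence $L^2(\cK) = L^2(\mu)$ and $\deg \mu = 1$.
\end{proof}

\noindent
A finite $F \subseteq \cF$ is \textbf{free} if, for every choice of open neighbourhoods $V_A$ of the $A \in F$, the set
\begin{equation}\label{eq:Z}
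Z = \{ x : \mu_x(V_A) > 0 \text{ for all } A \in F \}
\end{equation}
has positive measure.
By Fact~\ref{fact:kvn} a translate of a free set by an element of $G$ is free.

\begin{Lem}\label{lem:free}
For almost every $x$, every finite subset of $\supp \mu_x$ is free.
\end{Lem}

\begin{proof}
Fix a countable base of $\cF$.
Discard each set of the form \eqref{eq:Z} which is built from basic open sets and is null.
Every remaining $x$ has the stated property.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\noindent
We first define finite sets of times.
Fix $0 < \eta < 1$.
For $z = (A,B) \in \cF^2$ let $d_z = (d_A,d_B)$.
For $v \in \R$, $R \geq 0$, and $b \geq 1$ put
$$ \delta_z(v,R) := \max_{|s| \leq R} \| d_z(v+s) - d_z(s) \|, \qquad \gamma_z(b,R) := \min_{\eta \leq |w| \leq b} \delta_z(w,R). $$
Both are nondecreasing in $R$, and $\delta_z$ is $1$-Lipschitz in $v$.
We also allow $R = \infty$, with a supremum in place of the maximum.
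Given $L > 0$, we say that $v$ is \textbf{$b$-close} for $(z,L)$ if there is an $R \in [0,L]$ such that
$$ 2\gamma_z(b,R) \geq \gamma_z(b,L) > 4\delta_z(v,R). $$
Informally, $T^v z$ is a much better approximation to $z$ than any $T^w z$ with $\eta \leq |w| \leq b$.

\begin{Lem}\label{lem:close}
Let $y \in \cF^2$ be aperiodic and $M \geq 1$.
There is an open neighbourhood $U(M)$ of $y$ with the following property.
Suppose $T^v y \in U(M)$.
Then for every sufficiently large $L$ there is a neighbourhood of $y$ such that, for all $z$ in it and all $b \in [1,M]$,
\begin{enumerate}
\item $v$ is $b$-close for $(z,L)$,
\item $v + w$ is not $b$-close for $(z,L)$ whenever $\eta \leq |w| \leq b$.
\end{enumerate}
\end{Lem}

\begin{proof}
The function $\delta_y(w,\infty)$ is continuous in $w$, and is positive for $w \neq 0$ by aperiodicity.
So $\kappa := \gamma_y(M,\infty)/100$ is positive.
By Dini's theorem there is an $R_0$ such that $\delta_y(w,R_0) \geq \delta_y(w,\infty) - \kappa$ for all $|w| \leq M$.
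Let $U(M)$ be the set of $z$ such that $\|d_z - d_y\| < \kappa$ on $[-R_0 - M, R_0 + M]$.

Suppose $T^v y \in U(M)$ and $L \geq R_0$.
Suppose also that $\|d_z(s) - d_y(s)\| < \kappa$ for $|s| \leq L + M + |v|$.
Then $\delta_z(u,R)$ and $\delta_y(u,R)$ differ by at most $2\kappa$ when $|u| \leq M + |v|$ and $R \leq L$.
Fix $b \in [1,M]$ and let $\Gamma = \gamma_y(b,\infty)$, so $\Gamma \geq 100\kappa$.
For $R_0 \leq R \leq L$ we have $\Gamma - 3\kappa \leq \gamma_z(b,R) \leq \Gamma + 2\kappa$.
Therefore
\begin{equation}\label{eq:close}
2\gamma_z(b,R_0) \geq \gamma_z(b,L) \geq 97\kappa > 12\kappa \geq 4\delta_z(v,R_0).
\end{equation}
This proves (1).

Suppose that $\eta \leq |w| \leq b$ and that $R$ witnesses that $v + w$ is $b$-close.
If $R > R_0$ then $R_0$ is also a witness, by \eqref{eq:close} and monotonicity.
So we may suppose $R \leq R_0$.
For $|s| \leq R$ we have $\|d_y(v+w+s) - d_y(w+s)\| < \kappa$, so $\delta_y(v+w,R) \geq \delta_y(w,R) - \kappa$.
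It follows that
$$ \delta_z(v+w,R) \geq \delta_z(w,R) - 5\kappa \geq \gamma_z(b,R) - 5\kappa \geq \tfrac12 \gamma_z(b,L) - 5\kappa \geq \tfrac14 \gamma_z(b,L). $$
This contradicts the choice of $R$.
\end{proof}

\noindent
Fix an aperiodic $y$ and the neighbourhoods $U(M)$.
A sequence $1 \leq \tau_1 < \cdots < \tau_{2k}$ is \textbf{admissible} if its terms are at least $2$ apart and
$$ T^{\tau_j - \tau_l} y \in U(\tau_{l+1} + 1) \quad \text{whenever } l < j \text{ and } l \equiv j \pmod 2. $$
The terms of odd index are the times we want to define, and the others serve to separate them.
Given $z$, $L$, and reals $p \geq 1$, $u$, $u'$, we put
\begin{align*}
H &:= \{ b \in [p,u] : u - b \text{ is $b$-close for } (z,L) \}, \\
H' &:= \{ b \in [p+1,u'] : u' - b \text{ is $b$-close for } (z,L) \}, \\
S &:= \{ \sup (H \cap [p,b']) : b' \in H' \}.
\end{align*}

\begin{Lem}\label{lem:markers}
Let $\tau_1,\ldots,\tau_{2k}$ be admissible and let $p = \tau_1$, $u = \tau_{2k-1}$, $u' = \tau_{2k}$.
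There is an $L$ such that for all $z$ in some neighbourhood of $y$ we have $S = \{s_1,\ldots,s_k\}$ with $\tau_{2i-1} \leq s_i \leq \tau_{2i-1} + \eta$.
\end{Lem}

\begin{proof}
Put $\tau_{2k+1} = \tau_{2k}$.
For each $l \leq 2k$ apply Lemma~\ref{lem:close} with $M = \tau_{l+1} + 1$, taking $v = u - \tau_l$ if $l$ is odd and $v = u' - \tau_l$ if $l$ is even.
Its hypothesis holds by admissibility, or because $v = 0$.
Choose $L$ and a neighbourhood of $y$ which work for every $l$.
Use (1) with $b = \tau_l$, and (2) with $w = \tau_l - b$.
For odd $l$ this gives
$$ \tau_l \in H \quad \text{and} \quad H \cap [\tau_l + \eta, \tau_{l+1} + 1] = \emptyset, $$
and for even $l$ it gives the same statements for $H'$.

Consequently every $b' \in H'$ lies in $[\tau_l + 1, \tau_{l+1} + \eta)$ for some odd $l$.
Every odd $l$ occurs, as we can take $b' = \tau_{l+1}$.
For such $b'$ we have $H \cap [p,b'] = H \cap [p, \tau_l + \eta)$.
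The supremum of this set depends only on $l$ and lies in $[\tau_l, \tau_l + \eta]$.
\end{proof}

\noindent
Admissibility leaves enough room to make the views from the odd times independent.

\begin{Lem}\label{lem:times}
Let $\mu$ be an invariant measure and suppose that $y$ is aperiodic and has the property in Lemma~\ref{lem:return}.
Let $F$ be free, let $V_A$ be an open neighbourhood of each $A \in F$, and let $k \geq 1$.
Then there is an admissible sequence $\tau_1,\ldots,\tau_{2k}$ in $G$ such that
$$ \mu \left( \bigcap_{i=1}^k T^{-\tau_{2i-1}} V_{A_i} \right) > 0 \quad \text{for all } A_1,\ldots,A_k \in F. $$
\end{Lem}

\begin{proof}
Let $Z \in \cK$ be as in \eqref{eq:Z} and put $W_A = V_A \cap Z$.
Then $\mu_x(W_A) > 0$ for almost every $x \in Z$.
We prove the lemma with $W_A$ in place of $V_A$, choosing the terms in order.
Let $\tau_1 = 1$ and $\tau_2 = 3$.
Suppose that $j \geq 3$ and that $\tau_1,\ldots,\tau_{j-1}$ have been chosen.
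We look for $\tau_j$ of the form $\tau_{j-2} + t$.
The new admissibility conditions say that $t$ is large and that $T^t y$ lies in
$$ O = \bigcap T^{-(\tau_{j-2} - \tau_l)} U(\tau_{l+1} + 1), $$
where the intersection is over $l \leq j - 2$ with $l \equiv j \pmod 2$.
By the earlier conditions $O$ is a neighbourhood of $y$.
If $j$ is even then Lemma~\ref{lem:return} provides $t$.

Suppose $j = 2r+1$.
Let $C$ range over the finitely many sets
$$ T^{\tau_{j-2}} \left( \bigcap_{i=1}^r T^{-\tau_{2i-1}} W_{A_i} \right), \qquad A_1,\ldots,A_r \in F. $$
Each has positive measure by induction, and is contained in $W_{A_r} \subseteq Z$.
So $\int_C \mu_x(W_A) \, d\mu(x) > 0$ for every $A \in F$.
Lemma~\ref{lem:return} provides a large $t$ with $T^t y \in O$ and $\mu(C \cap T^{-t} W_A) > 0$ for all $C$ and $A$.
This is what we need.
\end{proof}

\noindent
We now define labels.
For $A \in \cF$ and $s \geq 0$ let $e_A(s) = \min\{s, d_A(s)\}$.
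For $\eps > 0$ put
$$ \ell_\eps(A,B) := \inf \{ s \geq 0 : |e_A(s) - e_B(s)| \geq \eps \}. $$
This is nondecreasing in $\eps$.
We say that $\eps$ is \textbf{regular} for $(A,B)$ if $\eps' \mapsto \ell_{\eps'}(A,B)$ is finite near $\eps$ and continuous at $\eps$.
All but countably many $\eps < \sup |e_A - e_B|$ are regular.
If $\eps$ is regular for $(A,B)$ then $\ell_\eps$ is continuous at $(A,B)$.
Indeed, for each small $\kappa > 0$ and all $(A',B')$ near $(A,B)$ we have
$$ \ell_{\eps - \kappa}(A,B) \leq \ell_\eps(A',B') \leq \ell_{\eps + \kappa}(A,B). $$
An \textbf{$\eps$-label} of $F \subseteq \cF$ is a number $\ell_\eps(A,B)$ such that $A,B \in F$ and $\eps$ is regular for $(A,B)$.

\begin{Prop}\label{prop:code}
Let $\cE$ be a family of subsets of $\R$ definable in an expansion $\cR$ of $(\R,<,+)$.
There is a definable family $\cQ$ of subsets of $\R^2$ with the following property.
Let $\mu$ be an invariant measure of degree greater than one on the scaling hull of $\cE$ along $(\lambda_j)$, and let $F$ be free for $\mu$.
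Let $\eps,\theta > 0$ and let $p_1,\ldots,p_k$ be ordered pairs of $\eps$-labels of $F$.
Then there are $j$ and $\{q_1,\ldots,q_k\} \in \cQ$ such that $\|\lambda_j q_i - p_i\| < \theta$ for all $i$.
\end{Prop}

\begin{proof}
Given $z \in \cF^2$ and $B_1,\ldots,B_4 \in \cF$, consider
$$ Q = \{ ( \ell_\eps(T^s B_1, T^s B_2), \ \ell_\eps(T^s B_3, T^s B_4) ) : s \in S \} \cap \R^2. $$
This set is defined by one fixed formula in $<$, $+$, and six unary predicates, with the parameters $1,\eta,L,p,u,u',\eps$.
Let $\cQ$ be the family of sets defined by this formula when the predicates are interpreted as closures of translates of members of $\cE$, and all seven parameters take arbitrary real values.
Then $\cQ$ is a definable family.
Multiplication by $\lambda_j$ is an automorphism of $(\R,<,+)$.
So if all six sets have the form $\lambda_j \cl(E - t)$ with $E \in \cE$, for one $j$, then $\lambda_j^{-1} Q \in \cQ$.

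Let $X$ be the scaling hull.
Write $p_i = (\ell_\eps(A_{i1},A_{i2}), \ell_\eps(A_{i3},A_{i4}))$ with $A_{ir} \in F$, where $\eps$ is regular for both pairs.
By continuity there are $\eta \in (0,1)$ and open neighbourhoods $V_A$ of the $A \in F$ such that
\begin{equation}\label{eq:label}
\| (\ell_\eps(T^s C_1, T^s C_2), \ell_\eps(T^s C_3, T^s C_4)) - p_i \| < \theta
\end{equation}
whenever $0 \leq s \leq \eta$ and $C_r \in V_{A_{ir}}$ for $r = 1,\ldots,4$.
By Lemmas~\ref{lem:return} and~\ref{lem:aperiodic} there is an aperiodic $y \in X^2$ to which Lemma~\ref{lem:times} applies.
We obtain an admissible sequence $\tau_1,\ldots,\tau_{2k}$ and points $B_1,\ldots,B_4 \in X$ such that
\begin{equation}\label{eq:views}
T^{\tau_{2i-1}} B_r \in V_{A_{ir}} \quad \text{for all } i \text{ and } r.
\end{equation}
Choose $p,u,u',L$ by Lemma~\ref{lem:markers}.

Condition \eqref{eq:views} is open in $B_1,\ldots,B_4$, and the conclusion of Lemma~\ref{lem:markers} holds on a neighbourhood of $y$.
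By the definition of $X$, for large $j$ we can approximate the four $B_r$ and the two coordinates of $y$ simultaneously by sets of the form $\lambda_j \cl(E - t)$.
Replace the $B_r$ by their approximations and let $z$ be the approximation of $y$.
Then $S = \{s_1,\ldots,s_k\}$ with $0 \leq s_i - \tau_{2i-1} \leq \eta$.
By \eqref{eq:label} and \eqref{eq:views} the point of $Q$ given by $s_i$ is within $\theta$ of $p_i$.
So $\lambda_j^{-1} Q$ is as required.
\end{proof}

\noindent We now prove Theorem~\ref{thm:main}.

\begin{proof}
Let $\cQ$ be as in Proposition~\ref{prop:code}.
To $Q \in \cQ$ and $c,r \in \R$ we associate a directed graph.
Its vertices are the first coordinates of those points of $Q$ whose second coordinate lies in $(c-r,c+r)$.
There is an edge from a vertex $a$ to a vertex $a'$ if $\|q - (a,a')\| < 2r$ for some $q \in Q$.
These graphs form a definable family.
By assumption some directed graph $\Delta$ on some $\{1,\ldots,n\}$ is not isomorphic to any of them.
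By Ramsey's theorem there is an $m \geq 1$ such that every colouring of the pairs from an $(m+1)$-element set with at most $n$ colours has a monochromatic triangle.

Suppose towards a contradiction that an invariant measure on a scaling hull of $\cE$ has degree greater than $m$.
Lemma~\ref{lem:free} gives a free set $F$ with $m+1$ elements.
After translating $F$ by an integer we may suppose that the functions $d_A$, $A \in F$, have distinct restrictions to $[1,\infty)$.
Then the $e_A$ are distinct.
Choose an $\eps$ which is regular for every pair of distinct elements of $F$, and colour $\{A,B\}$ by $\ell_\eps(A,B)$.
As $e_A(0) = e_B(0) = 0$, the continuous function $|e_A - e_B|$ equals $\eps$ at $\ell_\eps(A,B)$.
Three reals cannot be pairwise at distance $\eps$, so there is no monochromatic triangle.
Hence $F$ has $\eps$-labels $c_0 < c_1 < \cdots < c_n$.

Choose $\theta > 0$ so that these are at least $4\theta$ apart.
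Apply Proposition~\ref{prop:code} to the list consisting of $(c_i,c_0)$ for each $1 \leq i \leq n$ and $(c_i,c_{i'})$ for each edge $(i,i')$ of $\Delta$.
We obtain $j$ and $Q$.
Let $c = c_0/\lambda_j$ and $r = \theta/\lambda_j$.
The associated graph has exactly $n$ vertices $a_1,\ldots,a_n$, with $|\lambda_j a_i - c_i| < \theta$.
By the choice of $\theta$ there is an edge from $a_i$ to $a_{i'}$ if and only if $(c_i,c_{i'})$ is on our list.
So this graph is isomorphic to $\Delta$, contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:mult}}
\noindent
In this section $\cE = \{E\}$ and $\lambda_j = 1$.
We begin with (1), so $G = \R$.

\begin{proof}[Proof of Theorem~\ref{thm:mult}(1)]
Let $\mu$ be the given measure and $Y = \supp \mu$.
We have $\mu_x = \mu$, so $\deg \mu > 1$ and every finite subset of $Y$ is free.

We claim that for each $a > 1$ there is an $\eps$ such that every number in $(1,a]$ is an $\eps$-label of $Y$.
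As $Y$ is invariant and has at least two points, there are $\eps_0 > 0$ and open sets $V_1,V_2$ meeting $Y$ such that $|d_A(0) - d_B(0)| > 2\eps_0$ for $A \in V_1$ and $B \in V_2$.
Let $V$ be an open set meeting $Y$ such that $|d_A - d_B| < \eps_0$ on $[0,a+2]$ for all $A,B \in V$.
By Lemma~\ref{lem:return} there is a $t > a+2$ such that $V \cap T^{-t}V_1$ and $V \cap T^{-t}V_2$ have positive measure.
Pick $A \in Y$ in the first set and $B \in Y$ in the second.
For $\eps \in (\eps_0,2\eps_0)$ we have $a + 2 < \ell_\eps(A,B) < \infty$, and $\ell_\eps(A,B)$ is the least $s \geq 0$ with $|d_A(s) - d_B(s)| \geq \eps$.
Hence
$$ \ell_\eps(T^s A, T^s B) = \ell_\eps(A,B) - s \quad \text{for } 0 \leq s < \ell_\eps(A,B) - 1. $$
An $\eps \in (\eps_0,2\eps_0)$ which is regular for $(A,B)$ is thus regular for all of these translates.
The claim follows.

By Proposition~\ref{prop:code}, every finite subset of $(1,\infty)^2$ is approximated arbitrarily well, point by point, by members of $\cQ$.
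For positive $a,b,\alpha,\beta$ let $N(a,b,\alpha,\beta)$ say that some bounded $Q \in \cQ$ with at least two points satisfies the following.
\begin{itemize}
\item Distinct points of $Q$ have first coordinates more than $\alpha$ apart.
\item When $Q$ is ordered by the first coordinate, the second coordinate of each point minus that of its predecessor is less than $\beta$.
\item The last point minus the first point is a vector $(a',b')$ with $a' < a$ and $b' > b$.
\end{itemize}
This relation is definable.
It holds if and only if there is an integer $k \geq 1$ with $k\alpha < a$ and $b < k\beta$.
For one direction take $k = |Q| - 1$.
For the other, approximate a progression of $k+1$ points whose common difference lies in $(\alpha,a/k) \times (b/k,\beta)$.

A positive $x$ is an integer if and only if $N(a,b,1,1)$ holds whenever $0 < b < x < a$.
For positive $a,b,c,d$ we have $b/a < d/c$ if and only if $N(a,b,\alpha,\beta)$ and $N(d,c,\beta,\alpha)$ both hold for some $\alpha,\beta > 0$.
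To see the forward implication, take $\alpha,\beta$ small with $b/a < \beta/\alpha < d/c$.
So $(\R,<,+,E)$ defines $\Z$ and multiplication.
It therefore defines every Borel set \cite[37.6]{Kechris}.
\end{proof}

\noindent
To pass between $\Z$ and $\R$ we use Fact~\ref{fact:transfer}.
It follows from the Feferman--Vaught theorem \cite{FV}, since splitting a real into its integer and fractional parts interprets $(\R,<,+,\Z,E)$ in the disjoint union of $(\Z,<,+,E)$ with the decidable structure $([0,1),<,+ \bmod 1)$.

\begin{Fact}\label{fact:transfer}
Let $E \subseteq \Z$.
Then $(\Z,<,+,E)$ and $(\R,<,+,\Z,E)$ define the same subsets of each $\Z^n$.
If the first structure has a decidable theory then so does the second.
\end{Fact}

\begin{proof}[Proof of Theorem~\ref{thm:mult}(2)]
We take $G = \Z$ and work in $(\R,<,+,\Z,E)$.
The subshift generated by $E$ is the closure of $\{T^t E : t \in \Z\}$, so it is contained in the hull of $E$.
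Let $\mu$ be the given weakly mixing measure, or else an ergodic measure on the subshift with entropy $h > 0$, measured in bits.
The latter exists by the variational principle.
Let $D_x$ be the set of $n \geq 1$ such that two members of $\supp \mu_x$ agree on $\{1,\ldots,n-1\}$ and disagree at $n$.

We claim that $D_x$ has positive upper density for a set of $x$ of positive measure.
In the weakly mixing case $\supp \mu_x = \supp \mu$ is an infinite subshift, so $D_x$ contains every $n \geq 1$.
Consider the other case.
The Kronecker factor has entropy zero, so the conditional entropy of $x \cap [1,N]$ given $\cK$ is at least $hN$.
Members of $\supp \mu_x$ have at most $2^{|D_x \cap [1,N]|}$ different traces on $[1,N]$.
So $\int |D_x \cap [1,N]| \, d\mu(x) \geq hN$, and the claim follows from Fatou's lemma.
In particular $\deg \mu > 1$.

Fix an $x$ which satisfies the claim and Lemma~\ref{lem:free}, and let $D = D_x$.
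If $A,B \subseteq \Z$ first disagree, among the positive integers, at $n$, then $e_A = e_B$ on $[0,n-1]$ and $|e_A(n) - e_B(n)| = 1$.
So $n - 1 < \ell_\eps(A,B) < n$ for all $0 < \eps < 1$.
Given a finite $P \subseteq D^2$, choose such a pair in $\supp \mu_x$ for each coordinate occurring in $P$, and an $\eps$ regular for all of these pairs.
Proposition~\ref{prop:code} shows that $P$ is obtained from a member of $\cQ$ by rounding all coordinates up.
So some definable family contains every finite subset of $D - D$.

As $D$ has positive upper density, there is a maximal finite collection $D + t_1,\ldots,D + t_q$ of pairwise disjoint integer translates of $D$.
By maximality the sets $D - D + t_i$ cover $\Z$.
So some definable family contains every finite subset of $\Z$.
The squares are now definable: they are the elements of the finite sets $\{0 < 1 < \cdots\}$ all of whose second differences equal $2$.
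For $a \in \N$ we have $b = a^2$ if and only if $b$ and $b + 2a + 1$ are consecutive squares.
So multiplication on $\Z$ is definable, and we apply Fact~\ref{fact:transfer}.
\end{proof}

\section{Corollaries in $\Z$}
\noindent
We first show that an upper bound on pair correlations is incompatible with finite degree.

\begin{Thm}\label{thm:pair}
Let $E \subseteq \R$ and let $I_j$ be bounded intervals such that $E_j = E \cap I_j$ is finite and $n_j = |E_j| \to \infty$.
Let $g_j$ be the length of $I_j$ divided by $n_j$.
Suppose there is a $C \geq 1$ such that
$$ \limsup_{j \to \infty} \frac{1}{n_j} \left| \{ (x,x') \in E_j^2 : a g_j < x' - x \leq b g_j \} \right| \leq C(b-a) \quad \text{for all } 0 \leq a < b. $$
Then $(\R,<,+,E)$ defines all finite graphs.
\end{Thm}

\begin{proof}
Let $G = \R$ and let $\cE$ be the family of intersections of $E$ with intervals.
Let $\mu_j$ be the law of $(E_j - t)/g_j$, where $t$ is uniform on the interval obtained by extending $I_j$ to the left by $g_j$.
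After passing to a subsequence, $\mu_j$ converges weakly to a measure $\mu$.
This measure is invariant as $n_j \to \infty$, and it is concentrated on the scaling hull of $\cE$ along $(1/g_j)$.
By Theorem~\ref{thm:main} it is enough to show that $\deg \mu$ is infinite.

Let $0 < \eps < 1/C$ and let $O$ be the open set of those $A$ which meet $(0,\eps)$.
Under $\mu_j$ the expected number of points in $[\eps/4,3\eps/4]$ tends to $\eps/2$.
The expected number of unordered pairs of points in this interval is at most $C\eps^2/4 + o(1)$.
Meeting this interval is a closed condition, so inclusion-exclusion gives $\mu(O) \geq \eps/4$.
For $t \geq \eps$ the expected number of pairs in $(0,\eps) \times (t,t+\eps)$ is at most $2C\eps^2 + o(1)$.
So $\mu(O \cap T^{-t}O) \leq 2C\eps^2$.

Suppose that $\deg \mu = m < \infty$.
The function $x \mapsto \mu_x(\{x\})$ is invariant, hence $\cK$-measurable.
So almost every $\mu_x$ is uniform on at most $m$ points, and $\mu_x(O) \geq 1/m$ for almost every $x \in O$.
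By Lemma~\ref{lem:return} there are arbitrarily large $t$ with $\mu(O \cap T^{-t}O) \geq \mu(O)/2m$.
Thus $2C\eps^2 \geq \eps/8m$, which is false for small $\eps$.
\end{proof}

\noindent
We need two known results on the Liouville function.
Let $E$ be the set on which it equals $1$.
A \textbf{Furstenberg measure} is a weak limit point, as $N \to \infty$, of the measures
$$ \Big( \sum_{n \leq N} \frac1n \Big)^{-1} \sum_{n \leq N} \frac1n \, \delta_{E-n}. $$
It is a $\Z$-invariant measure on the hull of $E$.
For $x \subseteq \Z$ let $\chi_n(x)$ be $1$ if $n \in x$ and $-1$ otherwise.
An \textbf{infinite-step nilsystem} is an inverse limit of ergodic nilsystems.
An eigenvalue is \textbf{irrational} if it is not a root of unity.
Part (1) below is due to Tao \cite{Tao} and part (2) is the structural theorem of Frantzikinakis and Host \cite{FH}.

\begin{Fact}\label{fact:liouville}
Let $\mu$ be a Furstenberg measure.
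\begin{enumerate}
\item We have $\int \chi_0 \chi_h \, d\mu = 0$ for all $h \geq 1$.
\item The system $(\cF,\mu,T)$ is a factor of a system which has no irrational eigenvalue, and whose ergodic components are products of an infinite-step nilsystem with a Bernoulli system. Either of the two may be trivial.
\end{enumerate}
\end{Fact}

\noindent
We also use that a factor of an infinite-step nilsystem is an infinite-step nilsystem, and that an ergodic nilsystem with no irrational eigenvalue is finite, see \cite[Appendix A]{FH} and \cite{HK}.
We now prove Corollary~\ref{cor:arith}.

\begin{proof}
By Fact~\ref{fact:transfer} it suffices to show in each case that $(\R,<,+,\Z,E)$ defines all finite graphs.

\medskip \noindent
(1) Let $G = \Z$ and let $\mu$ be a Furstenberg measure.
By Theorem~\ref{thm:main} it suffices to show that $\deg \mu$ is infinite, so suppose it is finite.
By Fact~\ref{fact:liouville}(2), $\cK$ is generated by eigenfunctions whose eigenvalues are roots of unity.
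It contains the invariant $\sigma$-algebra.
So almost every ergodic component $\nu$ of $\mu$ is a finite-to-one extension of a system spanned by such eigenfunctions.
In particular $\nu$ has entropy zero.
Moreover $\nu$ has no irrational eigenvalue.
For the nonzero powers of a corresponding unimodular eigenfunction would be orthogonal to $L^2(\cK,\nu)$, so this function would be uniformly distributed on the circle under $\nu$-almost every $\mu_x$.
This is impossible as $\mu_x$ has finite support.

By Fact~\ref{fact:liouville}(2) almost every $\nu$ is a factor of the product of an infinite-step nilsystem with a Bernoulli system.
Having entropy zero, it is a factor of the first of these, which is the Pinsker factor of the product.
So $\nu$ is an infinite-step nilsystem with no irrational eigenvalue, that is, an inverse limit of finite systems.
Therefore $\int \chi_0 \chi_{n!} \, d\nu \to 1$ as $n \to \infty$.
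By dominated convergence $\int \chi_0 \chi_{n!} \, d\mu \to 1$, which contradicts Fact~\ref{fact:liouville}(1).

\medskip \noindent
(2) Let $P$ be the set of primes and $\Lambda = \log N$, or let $P$ be the set of sums of two squares and $\Lambda = \sqrt{\log N}$.
Then $|P \cap [0,N]| \asymp N/\Lambda$.
With $\varphi$ denoting Euler's function, we have
$$ |\{ n \leq N : n, n + h \in P \}| \ll \frac{h}{\varphi(h)} \cdot \frac{N}{\Lambda^2} \quad \text{uniformly for } 1 \leq h \leq N. $$
See \cite{HR} for primes and \cite{Rieger} for sums of two squares.
Choose $N_j \to \infty$ along which $E$ has positive relative density in $P$, and let $I_j = [0,N_j]$.
Then $n_j \asymp N_j/\Lambda$ and $g_j \asymp \Lambda$.
The function $h/\varphi(h)$ has a finite mean value.
So summing over $a g_j < h \leq b g_j$ bounds the number of pairs in Theorem~\ref{thm:pair} by a fixed multiple of $(b - a + o(1)) n_j$.
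Now apply that theorem.

\medskip \noindent
(3) Let $G = \R$.
Given $s \in [1,2]$, let $n(j)$ be the least $n$ with $g_n \geq sj$.
Then $g_{n(j)}/j \to s$, and so $(E - a_{n(j)})/j \to s\Z$.
Hence the scaling hull of $\{E\}$ along $(1/j)$ contains all translates of all these lattices.
Let $\mu$ be the law of $s\Z - t$, where $s$ is uniform on $[1,2]$ and $t$ is uniform on $[0,s)$.
An eigenfunction of frequency $\omega \neq 0$ would vanish almost everywhere outside the null set where $\omega s \in 2\pi\Z$, so there is none.
Thus $\cK$ is generated by $s$, and almost every $\mu_x$ is uniform on a circle.
So $\deg \mu$ is infinite and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BJW} P.~T. Bateman, C.~G. Jockusch, and A.~R. Woods, \emph{Decidability and undecidability of theories with a predicate for the primes}, J. Symbolic Logic \textbf{58} (1993), 672--687.

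\bibitem{BT} N.~Bhardwaj and C.-M. Tran, \emph{The additive groups of $\Z$ and $\mathbb{Q}$ with predicates for being square-free}, J. Symb. Log. \textbf{86} (2021), 1324--1349.

\bibitem{BGG} E.~B\"orger, E.~Gr\"adel, and Y.~Gurevich, \emph{The classical decision problem}, Springer, 1997.

\bibitem{Buchi} J.~R. B\"uchi, \emph{Weak second-order arithmetic and finite automata}, Z. Math. Logik Grundlagen Math. \textbf{6} (1960), 66--92.

\bibitem{Dekking} F.~M. Dekking, \emph{The spectrum of dynamical systems arising from substitutions of constant length}, Z. Wahrsch. Verw. Gebiete \textbf{41} (1978), 221--239.

\bibitem{FV} S.~Feferman and R.~L. Vaught, \emph{The first order properties of products of algebraic systems}, Fund. Math. \textbf{47} (1959), 57--103.

\bibitem{FHW} A.~Fornasiero, P.~Hieronymi, and E.~Walsberg, \emph{How to avoid a compact set}, Adv. Math. \textbf{317} (2017), 758--785.

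\bibitem{FH} N.~Frantzikinakis and B.~Host, \emph{The logarithmic Sarnak conjecture for ergodic weights}, Ann. of Math. (2) \textbf{187} (2018), 869--931.

\bibitem{Glasner} E.~Glasner, \emph{Ergodic theory via joinings}, Amer. Math. Soc., 2003.

\bibitem{HR} H.~Halberstam and H.-E. Richert, \emph{Sieve methods}, Academic Press, 1974.

\bibitem{H-discrete} P.~Hieronymi, \emph{Defining the set of integers in expansions of the real field by a closed discrete set}, Proc. Amer. Math. Soc. \textbf{138} (2010), 2163--2168.

\bibitem{H-two} P.~Hieronymi, \emph{Expansions of the ordered additive group of real numbers by two discrete subgroups}, J. Symb. Log. \textbf{81} (2016), 1007--1027.

\bibitem{HM} P.~Hieronymi and C.~Miller, \emph{Metric dimensions and tameness in expansions of the real field}, Trans. Amer. Math. Soc. \textbf{373} (2020), 849--874.

\bibitem{HS} P.~Hieronymi and C.~Schulz, \emph{A strong version of Cobham's theorem}, arXiv:2110.11858.

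\bibitem{HT} P.~Hieronymi and M.~Tychonievich, \emph{Interpreting the projective hierarchy in expansions of the real line}, Proc. Amer. Math. Soc. \textbf{142} (2014), 3259--3267.

\bibitem{HW-monadic} P.~Hieronymi and E.~Walsberg, \emph{Interpreting the monadic second order theory of one successor in expansions of the real line}, Israel J. Math. \textbf{224} (2018), 39--55.

\bibitem{HW-tetra} P.~Hieronymi and E.~Walsberg, \emph{A tetrachotomy for expansions of the real ordered additive group}, arXiv:1709.03150.

\bibitem{HK} B.~Host and B.~Kra, \emph{Nilpotent structures in ergodic theory}, Amer. Math. Soc., 2018.

\bibitem{HMY} W.~Huang, A.~Maass, and X.~Ye, \emph{Sequence entropy pairs and complexity pairs for a measure}, Ann. Inst. Fourier \textbf{54} (2004), 1005--1028.

\bibitem{KNO} T.~Karimov, J.~Nieuwveld, and J.~Ouaknine, \emph{Rich sequences and decidability of arithmetic theories}, arXiv:2609.20415.

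\bibitem{Kechris} A.~S. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem{Konieczny} J.~Konieczny, \emph{Decidability of extensions of Presburger arithmetic by generalised polynomials}, arXiv:2402.09647.

\bibitem{Kushnirenko} A.~G. Kushnirenko, \emph{On metric invariants of entropy type}, Russian Math. Surveys \textbf{22} (1967), no.~5, 53--61.

\bibitem{Nieuwveld} J.~Nieuwveld, \emph{On Presburger arithmetic expanded with prime numbers}, arXiv:2611.32977.

\bibitem{Putnam} H.~Putnam, \emph{Decidability and essential undecidability}, J. Symbolic Logic \textbf{22} (1957), 39--54.

\bibitem{Rieger} G.~J. Rieger, \emph{Aufeinanderfolgende Zahlen als Summen von zwei Quadraten}, Indag. Math. \textbf{27} (1965), 208--220.

\bibitem{Solomyak} B.~Solomyak, \emph{Dynamics of self-similar tilings}, Ergodic Theory Dynam. Systems \textbf{17} (1997), 695--738.

\bibitem{Tao} T.~Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016), e8.

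\bibitem{Walsberg} E.~Walsberg, \emph{Coarse dimension and definable sets in expansions of the ordered real vector space}, arXiv:1903.00736.

\end{thebibliography}

\end{document}
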